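\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\rf}{\mathfrak{r}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\torus}{\mathbf{T}}
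\newcommand{\Orth}{\mathrm{O}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\spn}{spn}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cl}{Cl}

\title[The optimal range in codimension two]{The optimal range of the local-global principle for quadratic forms in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ and $Q$ be positive definite integral quadratic forms in $n-2$ and $n$ variables, both allowed to vary. When $\disc(q)\disc(Q)$ is square-free, we determine the range in which almost every class in the genus of $Q$ represents $q$, up to an arbitrarily small power of the discriminants. In that range we prove the expected asymptotic formula. The condition $\min(q)\geq \disc(Q)\disc(q)^{\varepsilon}$ is sufficient, and the exponent of $\disc(Q)$ is best possible. No splitting conditions are imposed.

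The proof is a form of Linnik's ergodic method in which measure classification and the basic lemma are replaced by an argument about Zariski closures and by the polynomial method. Split primes are supplied by the recently established zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{lattice}, or a \emph{form}, we mean a free $\Z$-module of finite rank with a positive definite quadratic form whose Gram matrix is integral. Any integer-valued form is of this kind after doubling. The determinant of the Gram matrix is the discriminant. For lattices $q$ and $L$, let $r(q,L)$ be the number of primitive representations of $q$ by $L$, that is, of isometric embeddings $q\to L$ with torsion-free cokernel. For a lattice $Q$ put
\[
\mass(Q)=\sum_{L}\frac{1}{|\Orth(L)|},\qquad
w(L)=\frac{|\Orth(L)|^{-1}}{\mass(Q)},\qquad
r(q,\gen(Q))=\sum_L w(L)\,r(q,L),
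\]
where $L$ runs over the classes in the genus of $Q$. The analogous average over the spinor genus is $r(q,\spn(Q))$. Siegel's formula computes $r(q,\gen(Q))$ from local data, and the local-global problem asks when an individual class behaves like the average.

Let $n$ be the rank of $Q$ and let $\min(q)$ be the least non-zero value of $q$. In codimension at least three, Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW}, building on Ellenberg and Venkatesh \cite{EV}, proved that $r(q,Q)$ is close to $r(q,\gen(Q))$ once $\min(q)\geq C\disc(Q)^{A}$, for some $A$ and $C$ depending on $n$.

In codimension two the stabilizer of a representation is a torus, and much less is known even for fixed $Q$. The case $n=3$ is due to Duke and Schulze-Pillot \cite{DSP}. For $n=4$, Kim, Wieser and Yang \cite{KWY} proved $r(q,Q)\gg r(q,\spn(Q))$ for primitive $q$ of large minimum, under splitting conditions at two fixed primes. They rely on the measure classifications of Einsiedler and Lindenstrauss \cite{EL19,EL23}, which give no uniformity in $Q$. For $n\geq5$ the local-global principle is stated as a conjecture in \cite[Conj.~1.1]{KWY}.

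We treat codimension two in every rank, with $Q$ as large as a count of representations allows. From now on $q$ has rank $n-2$ and
\[
N=\disc(q)\disc(Q).
\]
A lattice representing $q$ also represents every sublattice $q'\subset q$. If $q'$ has rank $j$, its expected number of representations is $\disc(q')^{(n-j-1)/2}\disc(Q)^{-j/2}$, up to local densities. We therefore set
\[
\Theta(q,Q)=\min_{0\neq q'\subset q}\frac{\disc(q')^{(n-j-1)/2}}{\disc(Q)^{j/2}},\qquad j=\operatorname{rank}(q').
\]
If $\Theta(q,Q)$ is small, there are too few representations to reach most of the genus. Our main theorem says that this is the only obstruction.

\begin{theorem}\label{thm:main}
Fix $n\geq3$ and $\varepsilon\in(0,1)$. Let $q,Q$ be forms of ranks $n-2$ and $n$ such that $N$ is square-free and $q$ is represented by $Q$ over every $\Z_p$. The following holds as $N\to\infty$, uniformly in $q$ and $Q$.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
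\item If $\Theta(q,Q)\geq N^{\varepsilon}$, then
\[
r(q,L)=(1+o(1))\,r(q,\gen(Q))>0
\]
for a proportion $1-o(1)$ of the classes $L$ in the genus of $Q$.
\item If $\Theta(q,Q)\leq N^{-\varepsilon}$, then only a proportion $o(1)$ of these classes represent $q$.
\end{enumerate}
\end{theorem}

Since $\disc(q')\gg\min(q)^j$, part (1) applies whenever
\[
\min(q)\geq\disc(Q)\disc(q)^{\varepsilon}.
\]
If $\min(q)\asymp\disc(q)^{1/(n-2)}$ and $\min(q)\leq\disc(Q)^{1-\varepsilon}$, then part (2) applies, so the exponent of $\disc(Q)$ cannot be lowered. For binary forms and quaternary forms, the threshold is given by the two inequalities $\min(q)>\disc(Q)^{1/2}$ and $\disc(q)>\disc(Q)^2$. For $n=3$ a statement of this type was envisaged by Ellenberg, Michel and Venkatesh \cite[\S10]{EMV}. In that case Linnik's basic lemma is available. Our concern is $n\geq4$, where we know of no correspondingly sharp count of pairs of representations.

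Theorem~\ref{thm:main} follows from a result for arbitrary discriminants. Given a primitive representation $\jmath:q'\to L$ with $L\in\gen(Q)$, let $\rho(\jmath)$ be the $w$-average over $L'\in\gen(Q)$ of the number of $\jmath':q'\to L'$ for which $(L',\jmath')$ is everywhere locally isomorphic to $(L,\jmath)$. Let $K=\Q(\sqrt{-N})$ and let $d_K$ be its discriminant.

\begin{theorem}\label{thm:main2}
Fix $n\geq3$ and $\varepsilon\in(0,1)$. Let $q,Q$ be forms of ranks $n-2$ and $n$ with $r(q,\gen(Q))>0$. Assume the following.
\begin{enumerate}[label=\textnormal{(H\arabic*)}]
\item\label{H1} We have $\rho(\iota|_{q'})\geq N^\varepsilon$ for every primitive representation $\iota$ of $q$ by a lattice in $\gen(Q)$ and every primitive sublattice $0\neq q'\subsetneq q$.
\item\label{H2} Either $|d_K|^{1/2}\geq N^\varepsilon\mass(Q)$, or $q$ is anisotropic over $K$ and $r(q,\gen(Q))\geq N^\varepsilon$.
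\end{enumerate}
Then, uniformly as $N\to\infty$,
\[
\sum_{L}w(L)\,\big|r(q,L)-r(q,\spn(L))\big|=o\big(r(q,\gen(Q))\big).
\]
\end{theorem}

We record two consequences for $n=4$.

\begin{cor}\label{cor:supersingular}
Fix $\varepsilon>0$. Let $f$ be an integer-valued positive binary form of fundamental discriminant $-d$, and let $p$ be an odd prime inert in $\Q(\sqrt{-d})$. Suppose that $p\leq d^{1/4-\varepsilon}$ and $p\leq\min(f)\,d^{-\varepsilon}$. Then, as $d\to\infty$, a proportion $1-o(1)$ of the pairs $(X_1,X_2)$ of supersingular elliptic curves over $\overline{\F}_p$ admit isogenies $\alpha,\beta:X_1\to X_2$ with $\deg(u\alpha+v\beta)=f(u,v)$. Apart from $\varepsilon$, neither bound on $p$ can be relaxed.
\end{cor}

The second is a by-product for fixed $Q$. It has no splitting condition and gives an asymptotic formula in place of the lower bound of \cite{KWY}.

\begin{cor}\label{cor:fixed}
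Fix a quaternary form $Q$. Let $q$ run over binary forms with $r(q,\spn(Q))>0$. If $\disc(Q)$ is a square, assume also that $|d_K|\geq\disc(q)^\varepsilon$ for a fixed $\varepsilon>0$. Then $r(q,Q)\sim r(q,\spn(Q))$ as $\min(q)\to\infty$.
\end{cor}

\begin{remark}[Mixing conjecture]
Corollary~\ref{cor:supersingular} is a version of the mixing conjecture of Michel and Venkatesh in which the level grows as fast as the class number permits. At fixed level, the conjecture was proved under splitting and zero-free hypotheses by Khayutin \cite{Kh}, and recently without them by K.-S.~Kim \cite{Kim}. The use of many small split primes in place of measure rigidity appears in work of Blomer, Brumley and Radziwi\l\l{} \cite{BBR} and in \cite{Kim}. The latter draws these primes from the zero-free half-plane \cite{OAI} and applies a large deviation estimate to an average over them. We do the same in \S\ref{sec:end}.
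\end{remark}

\begin{remark}[Scope]
The preprint \cite{OAI} is used only in Lemma~\ref{lem:primes}. We do not obtain a power saving. When $Q$ grows, our results concern almost all classes and not every class. Theorems~\ref{thm:main}(1) and~\ref{thm:main2} do not cover the range $\min(q)=N^{o(1)}$.
\end{remark}

\subsection{Structure of the article}
The orthogonal complement of a representation $q\to L$ contains an isotropic line defined over $K$. This is a point of height $N^{O(1)}$ on the quadric of $L$. Reducing it modulo a split prime selects a Kneser neighbor of $L$ which again contains $q$. If these reductions are well spread, the spectral gap for neighbors yields equidistribution.
\begin{itemize}
\item In \S\ref{sec:translation}, we set up this action of the split primes.
\item In \S\ref{sec:closure}, we attach to each representation an approximate Zariski closure of small degree. Comparing its reductions with respect to two neighboring lattices shows that it is invariant under a torus. It is then a linear space or a rational subquadric. This is the main new step.
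\item In \S\ref{sec:polynomial}, we show that the reductions are well spread inside the Zariski closure, and we combine this with the spectral gap.
\item In \S\ref{sec:exclude}, we rule out linear spaces by \ref{H2} and proper subquadrics by \ref{H1}, and we prove Theorem~\ref{thm:main2}.
\end{itemize}
Appendix~\ref{sec:siegel} estimates $\rho$ by Siegel's formula and deduces Theorem~\ref{thm:main} and the corollaries.

\subsection{Some notations}
We put $D=\disc(q)$, $\Delta=\disc(Q)$ and $L_p=L\otimes\Z_p$. Implicit constants depend only on $n$ unless stated otherwise. By Minkowski, $|\Orth(L)|\ll1$ for all lattices of rank at most $n$. In particular, it does not matter whether proportions $o(1)$ are measured with or without the weights $w$.

In \S\S\ref{sec:translation}--\ref{sec:exclude} we fix $\eta\in(0,1)$ and take $N$ large in terms of $n,\varepsilon,\eta$. The symbol $o(1)$ refers to $N\to\infty$ with these parameters fixed. Varieties are over $\C$, and we view $K$ as a subfield of $\C$. The \emph{total degree} of a variety is the sum of the degrees of its irreducible components. By B\'ezout's inequality, the total degree of an intersection is at most the product of the total degrees.

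\section{Translation into an action of split primes}\label{sec:translation}

\subsection{Neighbors}
Let $L\in\gen(Q)$, let $p\nmid2\Delta$, and let $\xi\subset L/pL$ be an isotropic line. Choose isotropic vectors $e,e'\in L_p$ with $\langle e,e'\rangle=1$ such that $e$ reduces to a generator of $\xi$. The \emph{neighbor} $L(\xi)$ agrees with $L$ away from $p$ and satisfies
\[
L(\xi)_p=\Z_p\,p^{-1}e\oplus\Z_p\,pe'\oplus\big(L_p\cap\{e,e'\}^\perp\big).
\]
It depends only on $\xi$ and lies in $\gen(Q)$. The line $\xi$ is the image of $pL(\xi)$ in $L/pL$.

\subsection{Decorated lattices and the spectral gap}
A \emph{decorated lattice} $y$ is a lattice $L\in\gen(Q)$ with one of the following two structures.
\begin{enumerate}[label=(\Roman*)]
\item A primitive representation $\jmath:q'\to L$ of a lattice $q'$ of rank at most $n-3$. We put $V_y=\jmath(q')^\perp\subset L\otimes\Q$ and $M_y=2\Delta\disc(q')$.
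\item Isotropic lines $\xi_i\subset L/r_iL$ for distinct primes $r_1,\dots,r_s\nmid2\Delta$, where $s\geq0$. We put $V_y=L\otimes\Q$ and $M_y=2\Delta r_1\cdots r_s$.
\end{enumerate}
The \emph{genus} of $y$ is the set of isomorphism classes of decorated lattices that are everywhere locally isomorphic to $y$. We give a class $y'$ the mass $|\Aut(y')|^{-1}\asymp1$, and $L^2$-norms refer to these masses. In case (I) the genus has total mass $\rho(\jmath)\mass(Q)$.

By the theorems of Hasse--Minkowski and Witt, the genus of $y$ is
\[
\Orth_{V_y}(\Q)\backslash\Orth_{V_y}(\A_f)/\mathcal K_y,
\]
where $\mathcal K_y$ is the stabilizer of $y$, and the masses come from a Haar measure. The determinant and the spinor norm map the genus onto a finite abelian group of order at most $2\cdot4^{\omega(M_y)}$, where $\omega$ counts prime divisors; see \cite[\S3]{Che}. The fibers are the \emph{spinor genera}. They all have the same mass. Let $\Pi$ be the operator that averages over spinor genera.

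Let $p\nmid M_y$. Then $(L\cap V_y)_p$ is a unimodular orthogonal summand of $L_p$. Its reduction contains $\asymp p^{\dim V_y-2}$ isotropic lines $\xi$. For each of them $L(\xi)$ inherits the decoration, and we call the result $y(\xi)$. Let $T_p\phi(y)$ be the average of $\phi(y(\xi))$ over these lines. The operator $T_p$ is self-adjoint, has norm one and commutes with $\Pi$. All $p$-neighbors of the members of one spinor genus lie in a single spinor genus.

\begin{theorem}[Property $(\tau)$]\label{thm:tau}
For $p\nmid M_y$, the norm of $T_p$ on the kernel of $\Pi$ is $\ll p^{-1/4}$.
\end{theorem}

This is standard. By strong approximation, the kernel of $\Pi$ generates a representation without vectors invariant under $\mathrm{Spin}_{V_y}(\Q_p)$. If $\dim V_y\geq5$, one applies Oh's uniform bound for matrix coefficients \cite[Thm.~1.1]{Oh}. If $\dim V_y$ is $3$ or $4$, one applies the Jacquet--Langlands correspondence and the bound of Gelbart and Jacquet \cite{GJ}. See \cite[\S6]{Che} for the deduction. These are bounds on local components at $p$, so the constant depends only on $n$.

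\subsection{Split primes}
The following result is proved in \cite{OAI}. The second reference given there proves it with $11/12$ in place of $7/8$, which is all we need.

\begin{theorem}\label{thm:qrh}
No Dirichlet $L$-function has a zero with $\operatorname{Re}(s)>7/8$.
\end{theorem}

Call a prime ideal $\pf$ of $K$ \emph{good} if it lies over a prime $p\nmid2N$ that splits in $K$. Let $\Pcal(P)$ be the set of good primes with $P<p\leq2P$. It is stable under conjugation.

\begin{lemma}\label{lem:primes}
If $P\geq(\log N)^{30}$, then $\#\Pcal(P)=(1+o(1))P/\log P$.
\end{lemma}

\begin{proof}
The character $\chi$ of $K$ has conductor at most $4N$. By Theorem~\ref{thm:qrh} and the explicit formula,
\[
\sum_{P<p\leq2P}\chi(p)\log p\ll P^{11/12}\log^2(NP)=o(P).
\]
Only $O(\log N)$ primes divide $2N$, so the prime number theorem concludes the proof.
\end{proof}

\subsection{The space of representations}
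Fix a set $\Lcal$ of representatives for the classes in $\gen(Q)$, each with a Minkowski reduced basis. Then $\#\Lcal\asymp\mass(Q)$. Let $\Qcal_L\subset\PP(L\otimes\C)$ be the quadric of isotropic lines. It is irreducible of dimension $n-2$.

If $\iota:q\to L$ is a primitive representation, the plane $W=\iota(q)^\perp\subset L\otimes\Q$ has discriminant $N$ modulo squares. Hence $W\otimes K$ contains exactly two isotropic lines $\ell$ and $\bar\ell$. Let $\Rcal$ be a set of representatives for the isomorphism classes of triples
\[
x=(L_x,\iota_x,\ell_x)
\]
of this kind with $L_x\in\Lcal$. Let $\mu$ be the probability measure on $\Rcal$ proportional to $|\Aut(x)|^{-1}$. The orbit-stabilizer formula gives $\#\Rcal\asymp r(q,\gen(Q))\mass(Q)$ and
\begin{equation}\label{eq:pushforward}
\mu\{x:L_x=L\}=w(L)\,\frac{r(q,L)}{r(q,\gen(Q))}.
\end{equation}
We call a subset of $\Rcal$ \emph{negligible} if its measure is $O(\eta)$.

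Let $\torus_x(t)$ be the isometry which acts by $t$ on $\ell_x$, by $t^{-1}$ on $\bar\ell_x$, and trivially on $\iota_x(q)$. These isometries form the torus $\torus_x=\mathrm{SO}(W)$.

\begin{lemma}\label{lem:heights}
For $x\in\Rcal$ there are a generator $z_x\in L_x\otimes\Ocal_K$ of $\ell_x$ and a basis of $\iota_x(q)$ whose coordinates all have absolute value at most $N^{O(1)}$. The number $\lambda_x=\langle z_x,\bar z_x\rangle$ is a positive integer of size at most $N^{O(1)}$.
\end{lemma}

\begin{proof}
The lattices $L_x$, $\iota_x(q)$ and $W\cap L_x$ have discriminant at most $N$. So the vectors in their reduced bases have length $\ll N^{1/2}$, and their coordinates in the reduced basis of $L_x$ are $\ll N^{1/2}$. Let $w_1,w_2$ be a reduced basis of $W\cap L_x$, with Gram matrix $\left(\begin{smallmatrix}a&b\\b&c\end{smallmatrix}\right)$. Take $z_x=(-b\pm\sqrt{b^2-ac})\,w_1+aw_2$ with the appropriate sign.
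\end{proof}

\subsection{The action}
Let $\pf$ be a good prime over $p$, so that $K_\pf=\Q_p$. For $x\in\Rcal$ we have
\begin{equation}\label{eq:splitting}
(L_x)_p=\Z_pe\oplus\Z_pe'\oplus\iota_x(q)_p,\qquad\langle e,e'\rangle=1,
\end{equation}
where $e$ spans $\ell_x\otimes_KK_\pf$ and $e'$ spans $\ell_x\otimes_KK_{\bar\pf}=\bar\ell_x\otimes_KK_\pf$. Let $\xi_\pf(x)\subset L_x/pL_x$ be the line spanned by $e$. This is the reduction of $\ell_x$ modulo $\pf$. We have
\begin{equation}\label{eq:neighbor}
L_x(\xi_\pf(x))_p=\torus_x(p^{-1})\,(L_x)_p,
\end{equation}
so this neighbor contains $\iota_x(q)$ primitively. Let $\sigma_\pf x\in\Rcal$ be the triple isomorphic to $(L_x(\xi_\pf(x)),\iota_x,\ell_x)$, and fix an isomorphism $g_x$ from the latter triple to $\sigma_\pf x$. When $\pf$ is understood we write $x'=\sigma_\pf x$, and we regard $g_x$ as an isometry $L_x\otimes\Q\to L_{x'}\otimes\Q$.

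\begin{lemma}\label{lem:action}
The map $\sigma_\pf$ is a measure-preserving bijection of $\Rcal$ with inverse $\sigma_{\bar\pf}$. Given $L_x$ and $\xi_\pf(x)$, the lattice $L_{x'}$ is determined, there are $O(1)$ possibilities for $g_x$, and each of them determines $\xi_{\bar\pf}(x')$. Given only $L_x$, or only $L_{x'}$, there are $O(p^{n-2})$ possibilities for $g_x$.
\end{lemma}

\begin{proof}
By \eqref{eq:splitting} and \eqref{eq:neighbor}, the step at $\bar\pf$ undoes the step at $\pf$. Thus $g_xL_x=L_{x'}(\xi_{\bar\pf}(x'))$, and $g_x$ determines $\xi_{\bar\pf}(x')$. Automorphisms of $x$ lie in the commutative group $\torus_x$, so $x$ and $x'$ have isomorphic automorphism groups. Finally, an isometry $L_x(\xi_\pf(x))\to L_{x'}$ is unique up to $\Orth(L_{x'})$, and there are $O(p^{n-2})$ isotropic lines. The same applies to $g_x^{-1}$.
\end{proof}

\section{Rigidity of Zariski closures}\label{sec:closure}

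\subsection{Approximate Zariski closures}
The points $\ell_x$ with $L_x=L$ form a finite subset of $\Qcal_L$. We cover it by varieties whose dimension is as small as possible at a given scale of degrees.

\begin{lemma}\label{lem:regularize}
There are $\delta=\delta(n,\varepsilon,\eta)>0$, an integer $E$ with $N^\delta\leq E\leq N^{\varepsilon/(8n)}$, and irreducible varieties $Z_x$ with $\ell_x\in Z_x\subset\Qcal_{L_x}$ for $x\in\Rcal$, with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Each $Z_x$ has degree at most $E$. For each $L$, the degrees of the distinct $Z_x$ with $L_x=L$ add up to at most $nE$.
\item For each $L\in\Lcal$, let $\mathcal C_L$ be any collection of irreducible subvarieties of $\Qcal_L$ whose degrees add up to at most $E^{4n^2}$. Then the set of $x$ for which $\ell_x$ lies on a member of $\mathcal C_{L_x}$ of dimension less than $\dim Z_x$ is negligible.
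\end{enumerate}
\end{lemma}

\begin{proof}
For $0\leq k\leq n-3$, let $f_k(d)$ be the maximum of $\mu\{x:\ell_x\in Y_{L_x}\}$ over all families $(Y_L)_{L\in\Lcal}$ of closed subvarieties $Y_L\subset\Qcal_L$ of dimension at most $k$ and total degree at most $d$. Each $f_k$ is non-decreasing with values in $[0,1]$. Put
\[
A=4n^2+1,\qquad J=\lceil n/\eta\rceil,\qquad\delta=\frac{\varepsilon}{16nA^J},\qquad E_i=\lceil N^\delta\rceil^{A^i}.
\]
There is some $0\leq i<J$ such that $E=E_i$ satisfies
\begin{equation}\label{eq:stable}
f_k(E^A)\leq f_k(E)+\eta\qquad\text{for all }k.
\end{equation}
Choose a family $(Y^k_L)$ attaining $f_k(E)$, and put $Y_L^{n-2}=\Qcal_L$. Among the irreducible components of $Y^0_{L_x},\dots,Y^{n-2}_{L_x}$ that contain $\ell_x$, let $Z_x$ be one of least dimension. Then (a) holds.

If $\dim Z_x>k$, then $\ell_x\notin Y^k_{L_x}$. Adjoining the $k$-dimensional members of $\mathcal C_L$ to $Y^k_L$ gives a family of total degree at most $E^A$. By \eqref{eq:stable}, the newly covered points have measure at most $\eta$. Summing over $k$ proves (b).
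\end{proof}

We call $(L_x,Z_x)$ the \emph{label} of $x$. The set of all $x$ with a given label is a \emph{cell}. By (a),
\begin{equation}\label{eq:cells}
\#\{\text{cells}\}\ll E\mass(Q).
\end{equation}
For the rest of the proof we put
\[
P=E^{3n},\qquad\Pcal=\Pcal(P).
\]
Then $EP\leq N^{\varepsilon/2}$, and Lemma~\ref{lem:primes} applies to $\Pcal$.

\begin{lemma}[Equivariance]\label{lem:equivariance}
For each $\pf\in\Pcal$ we have $g_xZ_x=Z_{x'}$ outside a negligible set.
\end{lemma}

\begin{proof}
Suppose $g_xZ_x\neq Z_{x'}$, and let $C$ be an irreducible component of $g_xZ_x\cap Z_{x'}$ through $\ell_{x'}=g_x\ell_x$. Then $\dim C<\dim Z_{x'}$ or $\dim C<\dim Z_x$. By Lemmas~\ref{lem:action} and~\ref{lem:regularize}(a) and B\'ezout's inequality, the degrees of all $C$ that can occur for a given $L_{x'}$ add up to $O(P^{n-2}E^2)\leq E^{4n^2}$. The same holds for all $g_x^{-1}C$ that can occur for a given $L_x$. Apply Lemma~\ref{lem:regularize}(b) to $x'$ in the first case and to $x$ in the second.
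\end{proof}

Call a cell with label $(L,Z)$ \emph{dense} if every homogeneous polynomial of degree $E$ on $L\otimes\C$ which vanishes at $z_x$ for all $x$ in the cell vanishes on $Z$. Taking powers of linear forms shows that these $z_x$ then have the same linear span as $Z$.

\begin{lemma}\label{lem:dense}
Outside a negligible set, the cell of $x$ is dense and $\ell_x$ is a smooth point of $Z_x$.
\end{lemma}

\begin{proof}
Both claims are clear when $Z_x$ is a point. If a cell is not dense, its points lie on a proper hypersurface section of $Z$, of total degree at most $E\deg Z$.

The singular locus of $Z$ also lies on such a section. Indeed, a generic linear projection maps $Z$ finitely and birationally onto a hypersurface $F=0$ of degree $\deg Z$ in $\PP^{\dim Z+1}$. Take a non-zero partial derivative of $F$. Where it does not vanish, the hypersurface is smooth, hence normal, and so the projection is an isomorphism there.

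Both claims now follow from Lemma~\ref{lem:regularize}(b).
\end{proof}

\subsection{Invariance under the torus}
The variety attached to a dense cell has small height, so it reduces well modulo most $\pf\in\Pcal$. By equivariance this holds with respect to two lattices that differ by an element of $\torus_x$. The next proof shows that this forces invariance.

\begin{proposition}\label{prop:invariance}
Outside a negligible set, $Z_x$ is invariant under $\torus_x$.
\end{proposition}

\begin{proof}
Let $x$ lie in a dense cell. Let $S_x\subset\Sym^E(L_x\otimes K)$ be the span of the powers $z_u^E$, for $u$ in the cell of $x$. By density, $S_x\otimes\C$ is the span of all $v^E$ with $[v]\in Z_x$. An irreducible variety of degree at most $E$ is cut out set-theoretically by polynomials of degree $E$. Hence
\begin{equation}\label{eq:cutout}
Z_x=\{[v]:v^E\in S_x\otimes\C\}.
\end{equation}
Let $m=\dim S_x\ll E^{n-1}$. Let $\omega_x\in\bigwedge^m\Sym^E(L_x\otimes K)$ be the exterior product of a basis of $S_x$ consisting of powers $z_u^E$. Write
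\[
\omega_x=\sum_{|j|\leq Em}\omega_{x,j},\qquad\torus_x(t)\,\omega_{x,j}=t^j\omega_{x,j}.
\]
By \eqref{eq:cutout}, it is enough to show that only one $\omega_{x,j}$ is non-zero.

Let $\mathcal B$ be the basis of $L_x\otimes K$ formed by $z_x$, $\bar z_x$ and the basis of $\iota_x(q)$ from Lemma~\ref{lem:heights}. Its Gram determinant is $-\lambda_x^2D$. The coordinates of $\lambda_xDz_u$ in $\mathcal B$ lie in $\Ocal_K$ and have size at most $N^{O(1)}$. Exterior products of monomials in $\mathcal B$ form a basis of $\torus_x$-eigenvectors. In this basis the coordinates of $(\lambda_xD)^{Em}\omega_x$ lie in $\Ocal_K$ and have size at most $N^{O(E^n)}$. For each $j$ with $\omega_{x,j}\neq0$, pick one non-zero coordinate of weight $j$. Let $a_x\in\Ocal_K$ be the product of these coordinates and $\lambda_x$. Then
\[
a_x\neq0,\qquad\log|a_x|\ll E^{2n}\log N.
\]

Call $x$ \emph{regular at} $\pf\in\Pcal$ if its cell is dense and $\pf\nmid a_x$. In that case, after embedding $K$ in $K_\pf=\Q_p$, the set $\mathcal B$ is a basis of $(L_x)_p$. Every non-zero $\omega_{x,j}$ is then a primitive vector of $\bigwedge^m\Sym^E(L_x)_p$. A point of a dense cell is regular at all but $O(E^{2n}\log N)=o(\#\Pcal)$ primes. By Lemma~\ref{lem:dense} we can therefore fix one $\pf\in\Pcal$ at which all points outside a negligible set are regular.

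Outside a negligible set, both $x$ and $x'=\sigma_\pf x$ are regular at $\pf$, and $g_xZ_x=Z_{x'}$. Then $g_xS_x=S_{x'}$ and $g_x\torus_x(t)g_x^{-1}=\torus_{x'}(t)$. So there is $c\in K^\times$ with $g_x\omega_{x,j}=c\,\omega_{x',j}$ for all $j$. By regularity of $x'$, the non-zero $\omega_{x,j}$ all have the same $p$-adic norm with respect to the lattice
\[
g_x^{-1}(L_{x'})_p=\torus_x(p^{-1})\,(L_x)_p.
\]
By regularity of $x$, the norm of a non-zero $\omega_{x,j}$ with respect to this lattice is $|p^j|_p=p^{-j}$. Hence only one $j$ occurs.
\end{proof}

\subsection{Classification}
We distinguish two kinds of labels $(L,Z)$.
\begin{itemize}
\item The label is \emph{linear} if $Z=\PP(U\otimes_K\C)$ for a totally isotropic $K$-subspace $U\subset L\otimes K$. This includes the case of a point.
\item The label is \emph{quadric} if $Z=\Qcal_L\cap\PP(V\otimes\C)$ for a $\Q$-subspace $V\subset L\otimes\Q$ of dimension at least three. It is \emph{proper} if $V\neq L\otimes\Q$.
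\end{itemize}
These correspond to the unitary and to the orthogonal subgroups containing $\torus_x$.

\begin{proposition}\label{prop:classification}
Outside a negligible set, the label of $x$ is linear or quadric.
\end{proposition}

\begin{proof}
We may assume that the conclusions of Lemma~\ref{lem:dense} and Proposition~\ref{prop:invariance} hold at $x$. By density, the linear span $U\subset L_x\otimes\C$ of $Z_x$ is defined over $K$. The map
\[
\iota_x(q)\otimes\C\to\Qcal_{L_x},\qquad v\mapsto\Big[z_x+v-\frac{\langle v,v\rangle}{2\lambda_x}\,\bar z_x\Big]
\]
is an affine chart centered at $\ell_x$. In it $\torus_x(t)$ acts by $v\mapsto t^{-1}v$. So in this chart $Z_x$ is a cone which is smooth at its vertex, that is, a linear subspace $U_0$.

If $U_0$ is totally isotropic, then $Z_x=\PP(\C z_x\oplus U_0)$ and the label is linear. Otherwise the quadratic form has rank at least three on $\C z_x\oplus U_0\oplus\C\bar z_x$. The corresponding quadric is irreducible of dimension $\dim U_0$ and contains $Z_x$. Hence it equals $Z_x$, and
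\[
U=\C z_x\oplus U_0\oplus\C\bar z_x,\qquad Z_x=\Qcal_{L_x}\cap\PP(U).
\]
In particular $\ell_x\in Z_x\cap\PP(\bar U)$. If $\bar U\neq U$, this intersection is a proper subvariety of $Z_x$ of total degree at most two, and it depends only on the label. By Lemma~\ref{lem:regularize}(b) such $x$ form a negligible set. If $\bar U=U$, then $U$ is defined over $\Q$ and the label is quadric.
\end{proof}

\section{The polynomial method and expansion}\label{sec:polynomial}

\subsection{Spreading modulo split primes}
Suppose that each cell is partitioned into at most $P$ sets, called \emph{atoms}. Put
\[
\Lambda=(\log N)^{2n}.
\]
A point $x$ in an atom $a$ is \emph{heavy at} $\pf$ if
\[
\mu\{u\in a:\xi_\pf(u)=\xi_\pf(x)\}>\Lambda P^{-\dim Z_x}\mu(a).
\]
The next lemma adapts Walsh's auxiliary polynomial argument for ill-distributed sets \cite{Wal}; see also \cite{HV}. It takes the place of Linnik's basic lemma.

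\begin{lemma}\label{lem:spread}
On average over $\pf\in\Pcal$, the points heavy at $\pf$ have measure $O(\eta)$.
\end{lemma}

\begin{proof}
Fix an atom $a$ with label $(L,Z)$ and put $k=\dim Z$. If $k=0$ there are no heavy points, so let $1\leq k\leq n-2$. Among the coordinates on $L$, choose $k+1$ that are algebraically independent on the cone over $Z$. No non-zero homogeneous polynomial in them vanishes on $Z$. We consider such polynomials $F$ with integer coefficients and degree $d=\lfloor P/(\log N)^2\rfloor$. They have $\gg d^k$ coefficients.

For each $\pf\in\Pcal$, the points of $a$ heavy at $\pf$ occupy at most $P^k/\Lambda$ lines $\xi$. Vanishing of $F$ on one such line is a linear congruence modulo $p$. The polynomials that satisfy all these congruences form a subgroup of index at most
\[
(2P)^{\#\Pcal\cdot P^k/\Lambda}=\exp\big(O(P^{k+1}/\Lambda)\big).
\]
By the pigeonhole principle, this subgroup contains some $F\neq0$ with coefficients bounded by a number $B$ satisfying
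\[
\log B\ll1+\frac{P^{k+1}}{\Lambda d^k}\ll\frac{P}{\log N}.
\]
For $x\in a$ we have $F(z_x)\in\Ocal_K$, and Lemma~\ref{lem:heights} gives $|F(z_x)|\leq\exp(O(P/\log N))$. If $x$ is heavy at $\pf$, then $\pf\mid F(z_x)$. So if $x$ is heavy at $\eta\,\#\Pcal$ primes or more, then $F(z_x)$ lies in an ideal of norm at least $\exp(\eta P/2)$, and therefore $F(z_x)=0$.

Such points thus lie on a proper hypersurface section of $Z$ of total degree at most $P\deg Z$. Summed over the atoms above a given $L$, these degrees are at most $nEP^2\leq E^{4n^2}$. By Lemma~\ref{lem:regularize}(b), the points heavy at $\eta\,\#\Pcal$ primes or more form a negligible set. The other points contribute at most $\eta$ to the average.
\end{proof}

\subsection{Sparse sets have small measure}
We shall use the spectral gap in two situations. In each of them there is a union of cells $\Rcal'$, and each atom $a\subset\Rcal'$ carries a set $\Dcal(a)$ of decorated lattices. Cells outside $\Rcal'$ are not subdivided.

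\begin{enumerate}[label=(\Roman*)]
\item The set $\Rcal'$ consists of the points with proper quadric label, and the atoms are the cells. Fix one lattice in each isometry class of lattices. If $a$ corresponds to $V\subset L\otimes\Q$, let $q'$ be the fixed lattice isometric to $V^\perp\cap L$. Then $\Dcal(a)$ consists of the pairs $(L,\jmath)$, where $\jmath$ runs over the isometries $q'\to V^\perp\cap L$.
\item The set $\Rcal'$ consists of the points with $Z_x=\Qcal_{L_x}$. We are given good primes $\rf_1,\dots,\rf_s$ over distinct primes $r_i$ with $r_1\cdots r_s=N^{o(1)}$, and we put
\[
y(x)=(L_x,\xi_{\rf_1}(x),\dots,\xi_{\rf_s}(x)).
\]
The atoms in $\Rcal'$ are the level sets of $y$, and $\Dcal(a)=\{y(x)\}$ for $x\in a$. Each cell contains $N^{o(1)}\leq P$ atoms.
\end{enumerate}

In both situations $1\leq\#\Dcal(a)\ll1$, and each isomorphism class of decorated lattices occurs for $O(1)$ atoms. For $x\in a$ and $y\in\Dcal(a)$ we have $\dim Z_x=\dim V_y-2$ and $\ell_x\subset V_y\otimes K$. The definitions also give the following compatibility for $\pf\in\Pcal$.
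\begin{equation}\label{eq:compatible}
\begin{gathered}
\text{If $p\nmid M_y$ and $g_xZ_x=Z_{x'}$, then $x'$ lies in an atom $a'\subset\Rcal'$,}\\
\text{and $g_x$ carries $y(\xi_\pf(x))$ to a member of $\Dcal(a')$.}
\end{gathered}
\end{equation}
Finally, $M_y\leq N^{O(1)}$ if $a$ lies in a dense cell. This is clear in (II). In (I) it holds because $V$ is spanned by the integral vectors $z_x+\bar z_x$ and $\sqrt{d_K}\,(z_x-\bar z_x)$ with $x\in a$.

A set $\Scal$ of isomorphism classes of decorated lattices is \emph{$\theta$-sparse} if it carries at most a fraction $\theta$ of the mass of every spinor genus.

\begin{proposition}\label{prop:sparse}
In either situation, let $\Scal$ be $\theta$-sparse. Then the union of the atoms $a\subset\Rcal'$ for which $\Dcal(a)$ meets $\Scal$ has measure $\ll\eta+\Lambda\theta^{1/2}$.
\end{proposition}

\begin{proof}
Use Lemmas~\ref{lem:dense} and~\ref{lem:spread} and the bound on $M_y$, and average over $\Pcal$. This gives a prime $\pf\in\Pcal$ for which three sets are negligible: the points heavy at $\pf$, the points heavy at $\bar\pf$, and the points of $\Rcal'$ with $p\mid M_y$. Let $\Gcal$ be the set of $x$ in the union in question such that $p\nmid M_y$, $x$ is not heavy at $\pf$, $x'$ is not heavy at $\bar\pf$, and $g_xZ_x=Z_{x'}$. By Lemma~\ref{lem:equivariance} it suffices to bound $\mu(\Gcal)$.

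On the disjoint union of the genera of decorated lattices with $p\nmid M_y$, define
\[
\phi(y)=\Big(\sum_a\mu(a)\Big)^{1/2},
\]
where $a$ runs over the atoms for which $\Dcal(a)$ has a member isomorphic to $y$. Then $\|\phi\|_2\ll1$.

Let $a$ be an atom meeting $\Gcal$, let $k$ be the dimension of its variety, and choose $y_a\in\Dcal(a)$ with class in $\Scal$. For a line $\xi$ put
\[
\Gcal(a,\xi)=\{x\in\Gcal\cap a:\xi_\pf(x)=\xi\},
\]
and suppose that this set is non-empty. Its points are not heavy at $\pf$, so
\[
\mu(\Gcal(a,\xi))\leq\Lambda P^{-k}\phi(y_a)^2.
\]
By Lemma~\ref{lem:action}, $g_x$ takes $O(1)$ values on $\Gcal(a,\xi)$. For each value, the points $x'$ lie in a single atom $a'$ and have the same line $\xi_{\bar\pf}(x')$. By \eqref{eq:compatible} we have $\mu(a')\leq\phi(y_a(\xi))^2$. Since the points $x'$ are not heavy at $\bar\pf$ and $\sigma_\pf$ preserves $\mu$, we also get
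\[
\mu(\Gcal(a,\xi))\ll\Lambda P^{-k}\phi(y_a(\xi))^2.
\]
Take the geometric mean of the two bounds and sum over the $\asymp P^k$ lines $\xi$ in the definition of $T_p$. This yields
\[
\mu(\Gcal)\ll\Lambda\sum_a\phi(y_a)\,T_p\phi(y_a)\ll\Lambda\,\langle1_\Scal\phi,T_p\phi\rangle.
\]
The Cauchy--Schwarz inequality gives $\|\Pi(1_\Scal\phi)\|_2\leq\theta^{1/2}\|\phi\|_2$. By Theorem~\ref{thm:tau} we conclude that
\[
\mu(\Gcal)\ll\Lambda\big(\theta^{1/2}+P^{-1/4}\big).
\]
Since $\Lambda P^{-1/4}=o(1)$, the proposition follows.
\end{proof}

\section{Excluding proper subvarieties}\label{sec:exclude}

We now assume \ref{H1} and \ref{H2}.

\subsection{Linear labels}

\begin{lemma}\label{lem:linear}
The points with linear label form a negligible set.
\end{lemma}

\begin{proof}
Let $x$ have a linear label, given by $U\subset L_x\otimes K$. Since $\ell_x\subset U\subset\ell_x^\perp$, we have
\begin{equation}\label{eq:U}
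U=\ell_x\oplus U_0,\qquad U_0\subset\iota_x(q)\otimes K.
\end{equation}

Suppose that the second alternative in \ref{H2} holds. Then $U_0=0$, so the label determines $\ell_x$ and hence $\iota_x(q)$. The cell of $x$ therefore has $O(1)$ elements. By \eqref{eq:cells}, these cells have total measure $\ll E/r(q,\gen(Q))=o(1)$.

Suppose now that the first alternative holds. Let $c(x)\in\Cl(K)$ be the Steinitz class of the $\Ocal_K$-module $U\cap(L_x\otimes\Ocal_K)$. It depends only on the label. By \eqref{eq:splitting} and \eqref{eq:U}, replacing $L_x$ by $L_x(\xi_\pf(x))$ multiplies the top exterior power of this module by $\pf^{-1}\bar\pf$. Hence
\[
c(x')=[\pf]^{-2}c(x)\qquad\text{whenever }g_xZ_x=Z_{x'}.
\]
For $c\in\Cl(K)$ let $\psi(c)^2$ be the measure of the set of $x$ with linear label and $c(x)=c$, where $\psi(c)\geq0$. We must show that $\|\psi\|_2^2\ll\eta$. By Lemma~\ref{lem:equivariance}, every $\pf\in\Pcal$ satisfies
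\[
\sum_c\psi(c)\,\psi([\pf]^{-2}c)\geq\sum_c\min\big\{\psi(c)^2,\psi([\pf]^{-2}c)^2\big\}\geq\|\psi\|_2^2-O(\eta).
\]
Let $\mathsf A$ be the average over $\pf\in\Pcal$ of the translations by $[\pf]^2$. It is self-adjoint. Either $\|\psi\|_2^2\ll\eta$ and we are done, or $\psi\neq0$ and $\langle\mathsf A\psi,\psi\rangle\geq\frac12\|\psi\|_2^2$. In the latter case, for every integer $t\geq0$, Jensen's inequality and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:walk}
4^{-t}\|\psi\|_2^2\leq\langle\mathsf A^{2t}\psi,\psi\rangle\leq\pi_t\|\psi\|_1^2\leq\pi_t\cdot\#\operatorname{supp}(\psi)\cdot\|\psi\|_2^2.
\end{equation}
Here $\pi_t$ is the largest probability with which $[\pf_1\cdots\pf_{2t}]^2$ equals a given class, for independent uniform $\pf_i\in\Pcal$.

Let $t$ be maximal with $(2P)^{2t}<|d_K|/4$. It is bounded in terms of $\delta$. As $\Pcal$ is stable under conjugation, the most likely value of $[\pf_1\cdots\pf_{2t}]$ is the trivial class. A principal ideal of norm less than $|d_K|/4$ is generated by a rational integer. So the product is principal only if its factors can be grouped into conjugate pairs, which has probability at most $(2t/\#\Pcal)^t$. By genus theory $\#\Cl(K)[2]=N^{o(1)}$. Together with Lemma~\ref{lem:primes} this gives
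\[
\pi_t\leq N^{o(1)}P^{-t}\leq N^{o(1)}P\,|d_K|^{-1/2}.
\]
From \eqref{eq:walk} and \eqref{eq:cells} we obtain
\[
|d_K|^{1/2}\leq N^{o(1)}EP\mass(Q)\leq N^{\varepsilon/2+o(1)}\mass(Q),
\]
contrary to \ref{H2}.
\end{proof}

\subsection{Proper quadric labels}

\begin{lemma}\label{lem:quadric}
The points with proper quadric label form a negligible set.
\end{lemma}

\begin{proof}
We use situation (I). Let $\Scal$ be the set of classes of members of $\Dcal(a)$, where $a$ runs over the dense cells in $\Rcal'$. By \eqref{eq:cells} it has mass $\ll E\mass(Q)$.

Let $a$ be such a cell, with subspace $V\subset L\otimes\Q$, and let $x\in a$ and $y\in\Dcal(a)$. The space $V\otimes K$ contains $\ell_x$ and $\bar\ell_x$, so $V\supset\iota_x(q)^\perp$. As $\iota_x$ is primitive, $V^\perp\cap L=\iota_x(q')$ for a primitive sublattice $0\neq q'\subsetneq q$. By \ref{H1}, the genus of $y$ has mass
\[
\rho(\iota_x|_{q'})\mass(Q)\geq N^\varepsilon\mass(Q).
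\]
Since $M_y\leq N^{O(1)}$, this genus consists of $N^{o(1)}$ spinor genera of equal mass. Hence $\Scal$ is $\theta$-sparse with $\theta=EN^{-\varepsilon+o(1)}\leq N^{-\varepsilon/2}$. Proposition~\ref{prop:sparse} and Lemma~\ref{lem:dense} finish the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main2}}\label{sec:end}
By Proposition~\ref{prop:classification} and Lemmas~\ref{lem:linear} and~\ref{lem:quadric},
\begin{equation}\label{eq:full}
Z_x=\Qcal_{L_x}\quad\text{outside a negligible set.}
\end{equation}
Let $u(L)$ be the sign of $r(q,L)-r(q,\spn(L))$, and put $f=u-\Pi u$. Then $|f|\leq2$ and $\Pi f=0$. By \eqref{eq:pushforward},
\begin{equation}\label{eq:variation}
\sum_Lw(L)\,\frac{|r(q,L)-r(q,\spn(L))|}{r(q,\gen(Q))}=\int f(L_x)\,d\mu(x).
\end{equation}

Put $R=(\log N)^{40n}$ and $s=\lceil(\log\log N)^2\rceil$. By Lemma~\ref{lem:primes} we can choose $\rf_1,\dots,\rf_s\in\Pcal(R)$ over distinct primes $r_i$. Their product is $N^{o(1)}$, so we are in situation (II). Define
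\[
F(L,\xi_1,\dots,\xi_s)=\frac1s\sum_{i=1}^sf(L(\xi_i)).
\]
Each $\sigma_{\rf_i}$ preserves $\mu$, and so
\begin{equation}\label{eq:average}
\int f(L_x)\,d\mu(x)=\int F(y(x))\,d\mu(x).
\end{equation}

We claim that $\Scal=\{y:|F(y)|>\eta\}$ is sparse. The spin group of $L_{r_i}$ acts transitively on the isotropic lines modulo $r_i$. Hence a spinor genus of decorated lattices consists of all decorations of the lattices in an ordinary spinor genus $\mathfrak s$. For its normalized mass, $L$ is distributed according to the normalized mass on $\mathfrak s$. Given $L$, the lines $\xi_i$ are independent and uniform.

The conditional mean of $F$ given $L$ is $\frac1s\sum_iT_{r_i}f(L)$. On $\mathfrak s$, the function $T_{r_i}f$ depends only on the restriction of $f$ to one spinor genus, and that restriction has mean zero. By Theorem~\ref{thm:tau}, the conditional mean therefore has mean square $\ll R^{-1/2}$ on $\mathfrak s$. Apply Chebyshev's inequality to the conditional mean and Hoeffding's inequality to the deviation from it. This shows that $\Scal$ is $\theta$-sparse with
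\[
\theta\ll\eta^{-2}R^{-1/2}+\exp(-\eta^2s/32).
\]
Thus $\Lambda\theta^{1/2}=o(1)$. By Proposition~\ref{prop:sparse} and \eqref{eq:full}, we have $|F(y(x))|\leq\eta$ outside a negligible set. By \eqref{eq:average}, the quantity \eqref{eq:variation} is then $O(\eta)$ for all large $N$. The implicit constant depends only on $n$, and $\eta$ was arbitrary. This proves Theorem~\ref{thm:main2}.\qed

\appendix

\section{Consequences of the Siegel mass formula}\label{sec:siegel}

\subsection{Local densities}
Let $\Delta_0$ be the largest divisor of $\Delta$ composed of primes dividing $2D$. In the following standard estimate, $X^{o(1)}$ denotes a factor that lies between $c^{-1}X^{-\varepsilon'}$ and $cX^{\varepsilon'}$ for every $\varepsilon'>0$, with $c$ depending on $n$, $\Delta_0$ and $\varepsilon'$.

\begin{lemma}\label{lem:density}
Let $q'\subset q$ be a primitive sublattice of rank $j$, where $1\leq j\leq n-2$. As $\iota$ runs over the primitive representations of $q$ by lattices in $\gen(Q)$, the restrictions $\iota|_{q'}$ fall into $O_{\Delta_0}(1)$ classes under local isomorphism. The corresponding values of $\rho$ agree up to factors $O_{\Delta_0}(1)$, and
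\[
\rho(\iota|_{q'})=\disc(q')^{(n-j-1)/2}\,\Delta^{-j/2}\,\big(\Delta\disc(q')\big)^{o(1)}.
\]
\end{lemma}

\begin{proof}
Write $\jmath=\iota|_{q'}:q'\to L$. Siegel's formula for a single adelic orbit (see \cite{Wei} or \cite[Ch.~X]{Kne}) reads
\[
\rho(\jmath)\asymp\disc(q')^{(n-j-1)/2}\,\Delta^{-j/2}\prod_p\beta_p.
\]
Here $\beta_p$ is the local density of the orbit $\Orth(L_p)\jmath$ in its fiber under the map that sends an element of $\Hom(\Z_p^j,L_p)$ to its Gram matrix. The fiber has dimension $d=nj-j(j+1)/2$.

\textsc{Case 1:} $p\nmid2\Delta_0$. Then $L_p$ or $\iota(q)_p$ is unimodular, so the map $L_p\to\Hom(q',\Z_p)$ induced by $\jmath$ is surjective. By Witt's theorem over local rings \cite[\S4]{Kne}, the representations with this property form a single $\Orth(L_p)$-orbit. The Gram map is smooth at these points. Hence $\beta_p=p^{-d}\#\mathcal X(\F_p)$, where $\mathcal X$ is the smooth variety of such representations modulo $p$. It has a rational point and is homogeneous under the isometry group of $L/pL$. This group and the stabilizer have $O(1)$ components, and a connected linear group of dimension $m$ has between $(p-1)^m$ and $(p+1)^m$ points over $\F_p$. Therefore $\beta_p\asymp1$.

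If moreover $p\nmid\Delta\disc(q')$, then $\#\mathcal X(\F_p)$ is the quotient of the orders of two orthogonal groups, in $n$ and $n-j$ variables. This gives $\beta_p=1+O(p^{-2})$ for $j\leq n-3$. For $j=n-2$ it gives $\beta_p=(1-\chi(p)/p)^{-1}(1+O(p^{-2}))$, where $\chi$ is the character of $K$.

\textsc{Case 2:} $p\mid2\Delta_0$. Given $\Delta_0$, there are finitely many possibilities for $p$ and for the isometry class of $L_p$. The primitive maps $\Z_p^j\to L_p$ form a compact set. At each of them the Gram map is a submersion, and the tangent space of the fiber equals that of the $\Orth(L_p)$-orbit. By the implicit function theorem and compactness, there is $r$ such that two primitive maps with the same Gram matrix lie in the same orbit whenever they agree modulo $p^r$. So there are $O_{\Delta_0}(1)$ primitive orbits in each fiber, and each has density $\asymp_{\Delta_0}1$.

The lemma follows by multiplying these estimates. For $j=n-2$ we also use $L(1,\chi)=N^{o(1)}$.
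\end{proof}

\subsection{Proof of the global statements}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $N$ is square-free, we have $\Delta_0\leq2$, all representations of $q$ are primitive, and $\gen(Q)$ is a single spinor genus \cite[Ch.~11, Thm.~1.3]{Cas}. Local representability gives $r(q,\gen(Q))>0$.

Suppose $\Theta(q,Q)\geq N^\varepsilon$. Lemma~\ref{lem:density} gives $\rho(\iota|_{q'})\geq N^{\varepsilon/2}$ if $\disc(q')\leq N^{2n}$. For larger $\disc(q')$ and $j\leq n-3$, it gives $\rho(\iota|_{q'})\geq\disc(q')^{1/2}$. So \ref{H1} holds with $\varepsilon/2$. For square-free $\Delta$ the mass formula \cite{CS} gives $\mass(Q)=\Delta^{(n-1)/2+o(1)}$. As $|d_K|\geq N$, we get
\[
\frac{|d_K|^{1/2}}{\mass(Q)}\geq D^{1/2}\Delta^{-(n-2)/2}N^{-o(1)}\geq\Theta(q,Q)\,N^{-o(1)}.
\]
So \ref{H2} holds with $\varepsilon/2$ as well. Part (1) follows from Theorem~\ref{thm:main2} and Markov's inequality.

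Suppose $\Theta(q,Q)\leq N^{-\varepsilon}$, and let $q'$ attain the minimum. Then $q'$ is primitive and $\disc(q')\leq N^n$. Every $L$ representing $q$ carries a representation of the form $\iota|_{q'}$. By Lemma~\ref{lem:density}, the total weight of such $L$ is at most $N^{-\varepsilon+o(1)}$. This is part (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:supersingular}]
By Deuring's correspondence \cite[Ch.~42]{Voi}, the lattices $\Hom(X_1,X_2)$ with the form $2\deg$ lie in one genus. It has discriminant $p^2$ and mass $\asymp p^2$, and it is a single spinor genus. There are $\asymp p^2$ pairs $(X_1,X_2)$. Each class arises from $O(1)$ of them, because the lattice determines the two endomorphism rings up to order.

Take $q=2f$, so that $N=dp^2$, $\Delta_0=1$ and $d_K=-d$. The form $q$ is locally primitively represented, since the genus is split away from $p$ and $p$ is inert. Lemma~\ref{lem:density} turns the bound $p\leq\min(f)d^{-\varepsilon}$ into \ref{H1}, and the bound $p\leq d^{1/4-\varepsilon}$ gives \ref{H2}, in both cases with a smaller $\varepsilon$. Now apply Theorem~\ref{thm:main2}.

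For sharpness, take $q'=q$ or the sublattice spanned by a shortest vector. The values of $\rho$ are $d^{1/2}p^{-2}N^{o(1)}$ and $\min(f)\,p^{-1}N^{o(1)}$, and we argue as for Theorem~\ref{thm:main}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
Here constants may depend on $Q$. By \cite[Thm.~3.3]{KWY} there are $\delta_0,A,c_1,c_2>0$ such that
\[
\frac{r(q,Q)}{r(q,\spn(Q))}=1+O\big(\min(q)^{-1/A}\big)\qquad\text{if }c_1\leq\min(q)\leq c_2D^{\delta_0}.
\]
We may therefore assume $\min(q)\gg D^{\delta_0}$. Lemma~\ref{lem:density} then gives \ref{H1} for a small $\varepsilon$, and it gives $r(q,\gen(Q))=D^{1/2+o(1)}$. The binary form $q$ is isotropic over $K$ exactly when $\Delta$ is a square. Hence \ref{H2} holds in both cases, and Theorem~\ref{thm:main2} yields
\[
r(q,Q)=r(q,\spn(Q))+o\big(r(q,\gen(Q))\big).
\]

By Lemma~\ref{lem:density}, the primitive representations of $q$ fall into $O(1)$ local isomorphism classes of comparable mass. Each class is an orbit of $\Orth_W(\A_f)$, where $W=\iota(q)^\perp$. Its map to the set of spinor genera in $\gen(Q)$ is induced by a group homomorphism, so it has equal mass over all the spinor genera that it meets. As $r(q,\spn(Q))>0$, it follows that $r(q,\spn(Q))\gg r(q,\gen(Q))$. This completes the proof.
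\end{proof}

\end{document}
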